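\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\Oscr{\mathcal{O}}\def\Hscr{\mathcal{H}}\def\Kscr{\mathcal{K}}\def\Lscr{\mathcal{L}}
\def\Fscr{\mathcal{F}}\def\Mscr{\mathcal{M}}\def\Sscr{\mathcal{S}}\def\Ascr{\mathcal{A}}
\def\DB{\underline{\Omega}}\def\IO{I\Omega}\def\mex{\widetilde{\alpha}}
\def\Lotimes{\otimes^{L}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\DR}{DR}
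\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\MHM}{MHM}\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\td}{td}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\codim}{codim}

\title{Non-commutative resolutions of complete intersection singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complex isolated complete intersection singularity of even dimension has a non-commutative resolution if and only if it is a simple (ADE) hypersurface singularity. In all dimensions we determine the smooth projective complete intersections whose cone has a non-commutative resolution. They are the quadrics, the cubic surfaces and the even-dimensional intersections of two quadrics. For the last family we construct a resolution from a weighted projective line.

The necessary conditions follow from a result which allows non-isolated singularities: a local complete intersection with a non-commutative resolution is $k$-rational as soon as its singular locus has codimension at least $2k+2$. For complete intersections these results carry the theorem of Dao--Iyama--Takahashi--Vial on surface singularities over to higher dimension.
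\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}\label{sec:main}
The ground field in this paper is $\CC$. Varieties are integral, separated and of finite type. Modules are finitely generated right modules, and ``maximal Cohen--Macaulay'' is shortened to MCM. The singular locus of a variety $X$ is written $X_{\mathrm{sing}}$.

\begin{definition}
Let $R$ be a commutative noetherian ring.
\begin{enumerate}
\item A \emph{non-commutative resolution} (NCR) of $R$ is an algebra of finite global dimension of the form $\End_R(M)$, where $M$ is a faithful $R$-module \cite{DITV}.
\item A \emph{weak resolution} of $R$ is any $R$-algebra of finite global dimension which is finitely generated and faithful as an $R$-module.
\end{enumerate}
\end{definition}

Every NCR is a weak resolution. Both notions are preserved by completion at a closed point, so non-existence results are strongest when stated for complete local rings.

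\begin{theorem}\label{th:main}
Let $X$ be a variety of even dimension $n\ge 2$ which is a local complete intersection. Let $x$ be an isolated singular point of $X$ and put $R=\widehat{\Oscr}_{X,x}$. The following are equivalent.
\begin{enumerate}
\item $R$ has a weak resolution.
\item $R$ has an NCR.
\item $R$ has an NCR of the form $\End_R(R\oplus M)$ with $M$ an MCM module.
\item $R$ is a simple hypersurface singularity, i.e.\ it is of type $A_m$, $D_m$, $E_6$, $E_7$ or $E_8$.
\end{enumerate}
\end{theorem}

The problem of deciding which rings have an NCR was taken up by Dao, Iyama, Takahashi and Vial \cite{DITV}, see also \cite{DFI}. They solved it for normal surface singularities, where an NCR exists precisely when the singularity is rational \cite[Corollary 3.3]{DITV}. This gives the equivalence of (2) and (4) for $n=2$. In higher dimension they found finiteness conditions on Grothendieck groups, and they proved that rationality is necessary for certain standard graded rings \cite[Theorem 3.11]{DITV}. For \emph{crepant} non-commutative resolutions \cite{VdB} rationality is due to Stafford and Van den Bergh \cite{StVdB}.

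Theorem \ref{th:main} shows how far rationality is from being sufficient. For instance, the singularity $x_0^3+x_1^3+x_2^3+x_3^2+x_4^2=0$ is rational and factorial, yet it has no NCR. It was known that isolated hypersurface singularities of dimension $\ge 4$ have no crepant NCR \cite{Dao}, \cite[Appendix E]{SVdB}. Those arguments use the depth of $\End_R(M)$, on which we impose no condition, and they apply equally to simple singularities.

\subsection{The homogeneous case}
Theorem \ref{th:main} does not hold in odd dimension (see \S\ref{sec:odd}). For cones, however, we can give a complete answer for both parities.

\begin{theorem}\label{th:cones}
Let $V\subset\PP^{N-1}$ be a smooth complete intersection of positive dimension, defined by $r\ge 1$ equations of degree $\ge 2$, and let $R$ be its homogeneous coordinate ring. The following are equivalent.
\begin{enumerate}
\item The completion of $R$ at the vertex has a weak resolution.
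\item $R$ has an NCR $\End_R(M)$ with $M$ reflexive.
\item $V$ is a quadric, a cubic surface, or an even-dimensional intersection of two quadrics.
\end{enumerate}
\end{theorem}

Existence is classical for quadrics, and for cubic surfaces it is contained in \cite[\S7]{VdB}. For two quadrics we use a criterion (Proposition \ref{prop:criterion}) which turns a suitable tilting object in the graded stable category of MCM modules into an NCR. It is a non-crepant counterpart of the passage from tilting to cluster tilting objects studied in \cite{AIR}. A Hodge theoretic obstruction to the existence of such tilting objects was given by G\'elinas \cite[Proposition 2.2.21]{Gelinas}. In Theorem \ref{th:cones}(1) the resolution is not assumed to be graded.

\subsection{Non-isolated singularities}
The necessary conditions in both theorems come from the next result. It involves the $k$-rational singularities of Friedman and Laza \cite{FL}, which we recall in \S\ref{sec:lci}.

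\begin{theorem}\label{th:lci}
Let $X$ be a variety which is a local complete intersection and let $x\in X$ be a closed point such that $\widehat{\Oscr}_{X,x}$ has a weak resolution. If $k\ge0$ and $\codim X_{\mathrm{sing}}\ge 2k+2$ then $X$ is $k$-rational in a neighbourhood of $x$.
\end{theorem}

This is the best possible conclusion, since a $k$-rational local complete intersection always satisfies $\codim X_{\mathrm{sing}}\ge 2k+2$ \cite[Corollary 1.3]{CDM}.

To prove Theorem \ref{th:lci} we compare a weak resolution $\Lambda$ with an ordinary resolution $Y$. There are functors in both directions between their derived categories, and neither needs to be fully faithful. In \S\ref{sec:IC} we show that their composition is nevertheless invertible on the part of the Hochschild homology of $Y$ which belongs to the intersection complex of $X$. As $\Lambda$ has no Hochschild homology in negative degrees, a vanishing theorem results. For quotient singularities, a relation between NCRs and intersection cohomology was found earlier by P\u{a}durariu \cite{Pad}.

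We do not classify the odd-dimensional singularities which are not cones. In \S\ref{sec:odd} we record the numerical conditions that Theorem \ref{th:lci} imposes on them and we show that these conditions are sharp.

\section{Preliminaries}

\subsection{Algebraization of weak resolutions}
We write $\Lambda^e=\Lambda^{\circ}\otimes_\CC\Lambda$, and we call $\Lambda$ \emph{smooth} if it has a finite resolution by finitely generated projective $\Lambda^e$-modules. Recall that the global dimension of a module-finite algebra $\Lambda$ over a noetherian local ring equals the projective dimension of $\Lambda/\operatorname{rad}\Lambda$.

\begin{lemma}\label{lem:approx}
Let $x$ be a closed point of a normal variety $X$ such that $\widehat{\Oscr}_{X,x}$ has a weak resolution. Then $x$ has a connected affine \'etale neighbourhood $\Spec R$ such that $R$ has a smooth weak resolution.
\end{lemma}

\begin{proof}
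Let $(A,\mathfrak m)$ be the henselization of $\Oscr_{X,x}$ and let $\Gamma$ be a weak resolution of $\widehat A$. For $\ell\gg0$ there are exact sequences
\begin{equation}\label{eq:approx}
0\to\widehat A\to\Gamma,\qquad
\Gamma^{a_\ell}\xrightarrow{\ e\ }\Gamma^{a_\ell}\to\Gamma^{a_{\ell-1}}\to\cdots\to\Gamma^{a_1}\xrightarrow{\ d\ }\Gamma
\end{equation}
where $e$ is idempotent and $\operatorname{coker}d=\Gamma/\operatorname{rad}\Gamma$. We include a set of generators of $\mathfrak m$ among the entries of $d$, and we keep these entries fixed in what follows.

A presentation of $\Gamma$ as an $\widehat A$-module, its unit and multiplication, and the maps in \eqref{eq:approx} are given by finitely many elements of $\widehat A$. We need these to define an algebra, an idempotent and two complexes. After introducing auxiliary unknowns, this amounts to finitely many polynomial equations over $A$.

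Exactness is encoded as follows. Let $M_1\to M_2\to M_3$ be a complex, choose free presentations $F^i_1\to F^i_0$ of the $M_i$, and lift the maps to the $F^i_0$. Choose an exact sequence of finite free modules
\begin{equation}\label{eq:free}
F\xrightarrow{\ \psi\ }F^2_0\oplus F^3_1\to F^3_0 .
\end{equation}
The complex is exact at $M_2$ if and only if the first component of $\psi$ factors through $F^1_0\oplus F^2_1\to F^2_0$. This factorization, and the fact that \eqref{eq:free} is a complex, are again polynomial equations. By \cite[Lemma 3.1]{CdJ}, any complex which agrees with \eqref{eq:free} modulo a sufficiently high power of $\mathfrak m$ is exact.

Artin approximation \cite{Artin} therefore produces a finite $A$-algebra $\Gamma'$ with exact sequences as in \eqref{eq:approx}, all data being congruent to the original ones modulo $\mathfrak m$. The cokernel of the new map $d$ is killed by $\mathfrak m$, so it is $\Gamma'/\operatorname{rad}\Gamma'$. Hence $\Gamma'$ is a weak resolution of $A$.

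Write $\Gamma'=\Lambda\otimes_RA$, where $(\Spec R,x)$ is a connected affine \'etale neighbourhood and $\Lambda$ is a finite faithful $R$-algebra. Put $S=\Gamma'/\operatorname{rad}\Gamma'$. The localization of $\Lambda^e$ at $(x,x)$ has semisimple quotient $S^e$, and
\[
\Tor_i^{\Lambda^e}(\Lambda,S^e)=\Tor_i^\Lambda(S,S)=\Tor_i^{\Gamma'}(S,S)=0\qquad\text{for } i\gg0.
\]
So some syzygy of the bimodule $\Lambda$ is projective at $(x,x)$. The locus where this syzygy is not projective is a closed subset of the diagonal, and we remove it by shrinking $\Spec R$. Then $\Lambda$ is smooth, and in particular it has finite global dimension.
\end{proof}

\subsection{Hodge modules}\label{sec:hodge}
Our reference for mixed Hodge modules is \cite{Saito90}, and we follow the conventions of \cite[\S2.1]{CDM}. For $K\in D^b\MHM(X)$ the graded pieces $\gr^F_j\DR K$ of the de Rham complex are bounded complexes with coherent cohomology. They depend exactly on $K$ and they commute with proper direct images and \'etale pullbacks. Moreover
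\begin{equation}\label{eq:twistdual}
\begin{aligned}
\gr^F_j\DR(K(m))&=\gr^F_{j-m}\DR K,\\
\gr^F_j\DR(\mathbf DK)&=R\Hscr om(\gr^F_{-j}\DR K,\omega_X^\bullet).
\end{aligned}
\end{equation}
Let $n=\dim X$ and let $\IC_X$ be the intersection complex, which is pure of weight $n$. The Du Bois complexes \cite[Theorem 4.2]{Saito00} and their intersection analogues are
\[
\DB^p_X=(\gr^F_{-p}\DR\QQ^H_X)[p],\qquad \IO^p_X=(\gr^F_{-p}\DR\IC_X)[p-n].
\]
They vanish unless $0\le p\le n$. There are maps $\Omega^p_X\to\DB^p_X\to\IO^p_X$ which are isomorphisms on the smooth locus.

If $f:Y\to X$ is a projective resolution then $\IC_X[-n]$ is a direct summand of $f_*\QQ^H_Y$ by the decomposition theorem. So $\IO^p_X$ is a direct summand of $Rf_*\Omega^p_Y$. In particular it lives in degrees $\ge0$ and $\Hscr^0(\IO^p_X)$ is torsion free.

\begin{lemma}\label{lem:amplitude}
If $K\in\MHM(X)$ has support of dimension $\le s$ then $\gr^F_j\DR K$ has no cohomology in degrees $<-s$.
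\end{lemma}

\begin{proof}
Using the weight filtration we may assume that $K$ is pure with strict support. Then $K$ is a summand of the direct image of a Hodge module on a resolution of its support. On a smooth variety of dimension $\le s$ the de Rham complex starts in degree $\ge -s$, and derived direct images preserve this bound.
\end{proof}

\subsection{Higher rational singularities}\label{sec:lci}
Let $X$ be a variety which is a local complete intersection. It is \emph{$k$-Du Bois} if $\Omega^p_X\to\DB^p_X$ is an isomorphism for $p\le k$. Let $f:Y\to X$ be a log resolution which is an isomorphism over the smooth locus and put $E=f^{-1}(X_{\mathrm{sing}})_{\mathrm{red}}$. Then $X$ is \emph{$k$-rational} if $\Omega^p_X\to Rf_*\Omega^p_Y(\log E)$ is an isomorphism for $p\le k$. We collect the known facts that we need.

\begin{proposition}\label{prop:known}
Put $n=\dim X$ and $c=\codim X_{\mathrm{sing}}$.
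\begin{enumerate}
\item\label{k1} \cite[\S2.1]{CDM} There is an exact sequence of mixed Hodge modules
\[
0\to K_X\to\QQ^H_X[n]\to\IC_X\to0,
\]
where $K_X$ has weights $\le n-1$ and is supported on $X_{\mathrm{sing}}$.
\item\label{k2} \cite{Vetter} The sheaf $\Omega^p_X$ is reflexive for $p\le c-2$.
\item\label{k3} \cite[Corollary 13.9]{MP1} One has $\Hscr^q(\DB^p_X)=0$ for $1\le q<c-p-1$.
\item\label{k4} \cite[Theorem A]{MP2} If $X$ is $(p-1)$-Du Bois then
\[
R\Hscr om(\DB^p_X,\omega_X)\to R\Hscr om(\Omega^p_X,\omega_X)
\]
is injective on cohomology sheaves.
\item\label{k5} \cite[\S2.5]{CDM} $X$ is $k$-rational if and only if it is $k$-Du Bois and the canonical maps $\DB^p_X\to R\Hscr om(\DB^{n-p}_X,\omega_X)$ are isomorphisms for $p\le k$.
\item\label{k6} \cite[Theorem 1.1]{CDM}, \cite[Remark 4.21]{CDMO} Let $X$ be closed of codimension $r$ in a smooth variety $U$ and let $\mex$ be its minimal exponent. Then $X$ is $k$-rational if and only if $\mex>k+r$. For every singular point $x$ one has $\mex\le\dim U-\frac12\dim T_xX$.
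\end{enumerate}
\end{proposition}

\section{The intersection complex and Hochschild homology}\label{sec:IC}
This section contains the vanishing theorem on which the necessary conditions rest. In \S\ref{sec:corr} we check that Fourier--Mukai functors over $X$ act on Hochschild homology through morphisms of Hodge modules. In \S\ref{sec:split} we apply this to a weak resolution. The variety $X$ is not required to be a complete intersection here.

\subsection{Correspondences}\label{sec:corr}
Fix an affine variety $X=\Spec R$. For $K\in D^b\MHM(X)$ put
\[
h^{p,q}(K)=\mathbb H^{p+q}(X,\gr^F_{-p}\DR K),\qquad h_i(K)=\bigoplus_{p-q=i}h^{p,q}(K).
\]
By \eqref{eq:twistdual}, a morphism $K\to K'(m)[2m]$ induces maps $h^{p,q}(K)\to h^{p+m,q+m}(K')$. Hence $h_i$ is a functor on the category $\Mscr$ which has the same objects as $D^b\MHM(X)$ and whose morphisms are
\[
\Mscr(K,K')=\bigoplus_{m\in\ZZ}\Hom(K,K'(m)[2m]).
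\]

Let $g:Z\to X$ be projective with $Z$ smooth, and put $[Z]=g_*\QQ^H_Z$. Then $h^{p,q}[Z]=H^q(Z,\Omega^p_Z)$. The Hochschild--Kostant--Rosenberg theorem \cite{Keller98,Weibel} thus gives an identification
\[
\HH_i(\Perf Z)=h_i[Z].
\]
Under it a derived pullback acts by pullback of forms, and tensoring with a perfect complex acts by multiplication with its Chern character (cf.\ \cite{Cal}).

Pullbacks, multiplication by Chern classes, and the Gysin maps $b_!$ of morphisms $b:Z\to Z'$ over $X$ are all induced by morphisms in $\Mscr$. Here we trivialize the de Rham realization of $\QQ(1)$ in such a way that the two notions of first Chern class agree. These operations obey the projection formula, transversal base change, and the formulas for projective bundles and blowups.

\begin{lemma}\label{lem:RR}
Let $b:Z\to Z'$ be a morphism of smooth varieties which are projective over $X$. Then
\begin{equation}\label{eq:RR}
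\HH_*(Rb_*)(\alpha)=b_!\bigl(\alpha\cdot\td(T_Z-b^*T_{Z'})\bigr).
\end{equation}
In particular $\HH_*(Rb_*)$ is induced by a morphism $[Z]\to[Z']$ in $\Mscr$.
\end{lemma}

\begin{proof}
This is the Grothendieck--Riemann--Roch theorem. Since the varieties are not proper, we indicate why the usual proof \cite[\S15.2]{Fulton} applies. Both sides of \eqref{eq:RR} are compatible with composition, so it is enough to treat a projection $Z'\times\PP^a\to Z'$ and a closed embedding. In the first case the source is spanned by classes $\mathrm{pr}^*\alpha\cdot\ch\Oscr(j)$, and the claim is the Riemann--Roch theorem for $\PP^a$.

Write $\delta_b$ for the difference of the two sides of \eqref{eq:RR}, and let $b$ be a closed embedding with normal bundle $N$ of rank $c\ge1$. Let $\rho:P=\PP(N\oplus\Oscr)\to Z$ be the projective completion of $N$, with zero section $s$ and universal quotient bundle $Q$. The Koszul complex gives $\ch(s_*\Oscr_Z)=c_c(Q)\td(Q)^{-1}$, and we have $c_c(Q)=s_!(1)$ and $s^*Q=N$. Since $s^*\rho^*=\mathrm{id}$, the projection formula yields $\delta_s=0$.

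Let $\pi:B\to Z'\times\PP^1$ be the blowup along $Z\times0$. The fibre of $B$ over $0\in\PP^1$ is the union of the exceptional divisor $\epsilon:P\hookrightarrow B$ and the blowup $\widetilde Z'$ of $Z'$ along $Z$. Let $j:Z\times\PP^1\to B$ be the natural embedding and put $\beta=\delta_j(\mathrm{pr}^*\alpha)$. Transversal base change gives
\[
\beta|_{\widetilde Z'}=0,\qquad \beta|_P=\delta_s(\alpha)=0,\qquad \beta|_{Z'\times\infty}=\delta_b(\alpha).
\]
With $\zeta=c_1(\Oscr_P(1))$, the blowup formula allows us to write
\[
\beta=\pi^*\beta_0+\sum_{l=0}^{c-1}\epsilon_!(\zeta^l\rho^*\alpha_l).
\]
Then $0=\beta|_P=\rho^*(\beta_0|_Z)-\sum_l\zeta^{l+1}\rho^*\alpha_l$, so all $\alpha_l$ vanish. Pullback from $Z'$ to $\widetilde Z'$ is injective, and hence $\beta_0|_{Z'\times0}=0$. By the K\"unneth formula $\beta_0|_{Z'\times\infty}=0$ as well, which says that $\delta_b(\alpha)=0$.
\end{proof}

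\subsection{Splitting off the intersection complex}\label{sec:split}

\begin{proposition}\label{prop:split}
Let $X=\Spec R$ be an affine variety and let $\Lambda$ be a smooth weak resolution of $R$. Then for every $i\in\ZZ$ the vector space $\bigoplus_{p-q=i}\mathbb H^q(X,\IO^p_X)$ is a direct summand of $\HH_i(\Lambda)$.
\end{proposition}

\begin{proof}
Let $f:Y\to X$ be a projective resolution and put $\Lscr=\Oscr_Y\otimes_R\Lambda$. This is a coherent sheaf on which $\Lambda$ acts from both sides. Consider the functors
\begin{align*}
G&:\Perf Y\to\Perf\Lambda:\Fscr\mapsto R\Gamma(Y,\Fscr\Lotimes_{\Oscr_Y}\Lscr),\\
F&:\Perf\Lambda\to\Perf Y:P\mapsto P\Lotimes_\Lambda\Lscr.
\end{align*}
The first is well defined because $f$ is proper and $\Lambda$ has finite global dimension. The second is well defined because $Y$ is smooth. The composition $FG$ is the Fourier--Mukai functor with kernel
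\[
\Kscr=(\Lscr\boxtimes\Lscr)\Lotimes_{\Lambda^e}\Lambda,
\]
where we use the right action of $\Lambda$ on the first factor and the left action on the second.

Since $\Lambda$ is smooth, $\Kscr$ is a bounded complex of coherent sheaves on $Y\times Y$. For $t\in R$ the central element $t\otimes1-1\otimes t$ of $\Lambda^e$ annihilates $\Lambda$, so $\Kscr$ is supported on $W=Y\times_XY$. Let $X^\circ\subset X$ be a dense affine open set over which $f$ is an isomorphism and $\Lambda$ is free, say of rank $\nu$. As $\Lambda$ is faithful we have $\nu>0$. The restriction of $\Kscr$ to $X^\circ\times X^\circ$ is $\Oscr_\Delta^{\oplus\nu}$.

By d\'evissage, the Grothendieck group of bounded coherent complexes on $Y\times Y$ with support in $W$ is $G_0(W)$. The diagonal is the only closed subvariety of $W$ which dominates $X$. Using resolution of singularities and induction on the dimension of the support, we obtain in this group
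\begin{equation}\label{eq:class}
[\Kscr]=\nu[\Oscr_\Delta]+\sum_jn_j\,[R(a_j,b_j)_*\Oscr_{Z_j}].
\end{equation}
Here $n_j\in\ZZ$, the $Z_j$ are smooth and projective over $X$, the $a_j,b_j:Z_j\to Y$ are morphisms over $X$, and no $Z_j$ dominates $X$.

Every such complex defines an endofunctor of $\Perf Y$, because $W$ is proper over $Y$. By the additivity of Hochschild homology \cite{Keller99}, the induced map on $\HH_*(\Perf Y)$ depends only on the class of the complex in $G_0(W)$. The kernel $R(a_j,b_j)_*\Oscr_{Z_j}$ defines the functor $Rb_{j*}La_j^*$. So \eqref{eq:class} and Lemma \ref{lem:RR} show that $\HH_i(FG)=h_i(u)$, where
\[
u=\nu\cdot\mathrm{id}+\sum_jn_ju_j\in\Mscr([Y],[Y])
\]
and $u_j$ factors through $[Z_j]$.

Put $I=\IC_X[-\dim X]$. Choose $\iota:I\to[Y]$ and $\pi:[Y]\to I$ in $D^b\MHM(X)$ with $\pi\iota=\mathrm{id}$, and write
\[
\pi u\iota=\sum_me_m,\qquad e_m\in\Hom(\IC_X,\IC_X(m)[2m]).
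\]
For $m<0$ we have $e_m=0$, since $\IC_X$ and $\IC_X(m)$ both lie in the heart $\MHM(X)$. The endomorphism $e_0$ of $\IC_X$ is a scalar which can be computed on any dense open set. We choose one on which all $[Z_j]$ vanish and find $e_0=\nu$. For $m>0$ the map induced by $e_m$ sends $h^{p,q}(I)$ to $h^{p+m,q+m}(I)$, and these spaces vanish unless $0\le p\le\dim X$.

Thus $h_i(\pi u\iota)$ is the sum of $\nu\cdot\mathrm{id}$ and a nilpotent operator, so it is invertible. On the other hand it equals $h_i(\pi)\HH_i(F)\HH_i(G)h_i(\iota)$, so it factors through $\HH_i(\Lambda)$. Since $h^{p,q}(I)=\mathbb H^q(X,\IO^p_X)$, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:vanishing}
Let $x$ be a closed point of a normal variety $X$ such that $\widehat{\Oscr}_{X,x}$ has a weak resolution. Then in a neighbourhood of $x$ we have
\[
\Hscr^q(\IO^p_X)=0\qquad\text{for } q>p.
\]
\end{corollary}

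\begin{proof}
The assertion is \'etale local. By Lemma \ref{lem:approx} we may assume that we are in the situation of Proposition \ref{prop:split}. An ordinary algebra has $\HH_i=0$ for $i<0$, and $\mathbb H^q(X,\IO^p_X)=\Gamma(X,\Hscr^q(\IO^p_X))$ because $X$ is affine.
\end{proof}

\section{Proofs of Theorems \ref{th:lci} and \ref{th:main}}

\subsection{Higher rationality}
We prove Theorem \ref{th:lci} together with a supplement which will be needed for cones.

\begin{proposition}\label{prop:lci}
Under the hypotheses of Theorem \ref{th:lci} the following hold in a neighbourhood of $x$.
\begin{enumerate}
\item\label{l1} $\Omega^p_X\to\IO^p_X$ is an isomorphism for $p\le k$.
\item\label{l2} $X$ is $k$-Du Bois, and $\gr^F_{-p}\DR K_X=0$ for $p\le k$.
\item\label{l3} $X$ is $k$-rational.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $n=\dim X$ and $c=\codim X_{\mathrm{sing}}\ge2k+2$. As $c\ge2$, the variety $X$ is normal. We shrink it so that the vanishing in Corollary \ref{cor:vanishing} holds everywhere. Proposition \ref{prop:known}\eqref{k1} gives distinguished triangles
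\begin{equation}\label{eq:triangle}
(\gr^F_{-p}\DR K_X)[p-n]\to\DB^p_X\to\IO^p_X\to{}.
\end{equation}

\eqref{l1} Let $p\le k$. We first show that $\Hscr^q(\IO^p_X)=0$ for all $q>0$. For $q>p$ this is Corollary \ref{cor:vanishing}. If $1\le q\le p$ then $p+q+1\le2k+1<c$. Consider the exact sequence
\[
\Hscr^q(\DB^p_X)\to\Hscr^q(\IO^p_X)\to\Hscr^{p+q+1-n}(\gr^F_{-p}\DR K_X).
\]
Its first term vanishes by Proposition \ref{prop:known}\eqref{k3}. Its last term vanishes by Lemma \ref{lem:amplitude}, since $p+q+1-n<-(n-c)$.

So $\IO^p_X$ is a torsion free sheaf. By Proposition \ref{prop:known}\eqref{k2} the sheaf $\Omega^p_X$ is reflexive. The map $\Omega^p_X\to\IO^p_X$ is an isomorphism outside a set of codimension $\ge2$, and therefore it is an isomorphism.

\eqref{l2} By \eqref{l1} the map $\Omega^p_X\to\DB^p_X$ has a left inverse for $p\le k$. Hence its dual is surjective on cohomology. If $X$ is $(p-1)$-Du Bois then the dual is also injective on cohomology, by Proposition \ref{prop:known}\eqref{k4}, and so $X$ is $p$-Du Bois. By induction $X$ is $k$-Du Bois. It follows that $\DB^p_X\to\IO^p_X$ is an isomorphism for $p\le k$, and \eqref{eq:triangle} gives the second assertion.

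\eqref{l3} We use a weight argument of the kind found in \cite{PP}. By \eqref{l2} and \eqref{eq:twistdual} we have $\gr^F_p\DR(\mathbf DK_X)=0$ for $p\le k$. This condition says that one particular step of the Hodge filtration on $\mathbf DK_X$ is zero \cite[Lemma 2.1]{CDM}. By strictness it passes to all subquotients.

Let $K_w=\gr^W_wK_X$. A polarization identifies $\mathbf DK_w$ with $K_w(w)$, so $\gr^F_j\DR K_w=0$ for $j\le k-w$. Only weights $w\le n-1$ occur. Hence $\gr^F_{p-n}\DR K_X=0$ for $p\le k$, and by \eqref{eq:triangle} we get $\DB^{n-p}_X\cong\IO^{n-p}_X$. From $\mathbf D\IC_X\cong\IC_X(n)$ and \eqref{eq:twistdual} we now obtain
\[
R\Hscr om(\DB^{n-p}_X,\omega_X)\cong R\Hscr om(\IO^{n-p}_X,\omega_X)\cong\IO^p_X\cong\Omega^p_X .
\]
So the canonical map in Proposition \ref{prop:known}\eqref{k5} is a map between reflexive sheaves. Being an isomorphism on the smooth locus, it is an isomorphism.
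\end{proof}

\subsection{Isolated singularities}

\begin{corollary}\label{cor:exponent}
Let $x$ be an isolated singular point of a local complete intersection $X$ of dimension $n\ge2$, with $\dim T_xX=n+r$. Let $\mex$ be the minimal exponent at $x$ for a local embedding of codimension $r$. If $\widehat{\Oscr}_{X,x}$ has a weak resolution then
\[
\Bigl\lfloor\frac n2\Bigr\rfloor+r-1<\mex\le\frac{n+r}2 .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:lci} with $k=\lfloor n/2\rfloor-1$ and use Proposition \ref{prop:known}\eqref{k6}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are trivial. A simple singularity has only finitely many indecomposable MCM modules \cite{Knorrer}, and the endomorphism ring of their direct sum has finite global dimension \cite{Leuschke}. Thus (4)$\Rightarrow$(3).

Assume (1). As $n$ is even, Corollary \ref{cor:exponent} gives $r-1<r/2$. So $r=1$ and $\mex>n/2$. Lemma \ref{lem:simple} below now gives (4).
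\end{proof}

The last step relied on a well-known characterization of simple singularities.

\begin{lemma}\label{lem:simple}
An isolated hypersurface singularity of dimension $n\ge2$ with $\mex>n/2$ is simple.
\end{lemma}

\begin{proof}
For an isolated hypersurface singularity $\mex$ is the smallest spectral number, normalized so that it equals the sum of the weights for a quasi-homogeneous polynomial of degree one. A singularity which is not simple deforms to one of type $P_8$, $X_9$ or $J_{10}$ \cite[\S15]{AGV}. These have weights $(\frac13,\frac13,\frac13)$, $(\frac14,\frac14,\frac12)$ and $(\frac13,\frac16,\frac12)$, followed by $n-2$ weights equal to $\frac12$. So their minimal exponent is $n/2$. By the semicontinuity of the spectrum \cite{Steenbrink} the original singularity has $\mex\le n/2$.
\end{proof}

\section{The homogeneous case}

\subsection{A criterion for the existence of an NCR}
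Let $R=\CC\oplus R_1\oplus R_2\oplus\cdots$ be a finitely generated graded Gorenstein ring with an isolated singularity. We write $\Hom_0$ for homomorphisms of degree zero and $\Sscr$ for the stable category of graded MCM modules. Recall that $\Sscr(T,N[i])=\Ext^i_R(T,N)_0$ for $i>0$. Recall also that the ungraded stable $\Hom$ and the higher $\Ext$ between MCM modules are finite dimensional.

\begin{proposition}\label{prop:criterion}
Let $T$ be a tilting object in $\Sscr$ such that $A=\Sscr(T,T)$ has finite global dimension. Assume that
\begin{align}
\Sscr(T,T(j)[i])&=0\qquad\text{for } j\ge0,\ i>0,\label{eq:pos}\\
\Sscr(T,T(j)[i])&=0\qquad\text{for } j<0,\ i\le0.\label{eq:neg}
\end{align}
Then $\Lambda=\End_R(R\oplus T)$ has finite global dimension.
\end{proposition}

\begin{proof}
For a graded $R$-module $N$ let $\widehat N$ be the graded $\Lambda$-module $\Hom_R(R\oplus T,N)$. Let $e\in\Lambda$ be the idempotent belonging to $R$. The stable endomorphism ring $\underline\Lambda=\Lambda/\Lambda e\Lambda$ is finite dimensional. By \eqref{eq:neg} it is non-negatively graded with $\underline\Lambda_0=A$. So its graded simple modules are the degree shifts of the simple $A$-modules.

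\emph{Step 1: resolutions by $T$.} Call a graded MCM module $N$ \emph{positive} if $\Sscr(T,N[i])=0$ for $i>0$. Under the equivalence $\Sscr\cong D^b(A)$ a positive module becomes a bounded complex of projectives in degrees $\le0$. Lifting the corresponding triangles to short exact sequences, we get an exact sequence
\begin{equation}\label{eq:res}
0\to P_\ell\to\cdots\to P_0\to N\to0
\end{equation}
in which each $P_a$ is the sum of a module in $\add T$ and a graded free module.

If $N$ is positive then so is $N(1)$, by \eqref{eq:res} and \eqref{eq:pos}. For arbitrary $N$ the module $N(j)$ is positive when $j\gg0$. Indeed, $N[a]$ is positive for some $a$, so $\Sscr(T,N(j)[i])=0$ for $i>a$ and $j\ge0$. For the remaining values $0<i\le a$ we use that $\Ext^i_R(T,N)$ is finite dimensional.

\emph{Step 2: the simple $\underline\Lambda$-modules.} Let $S$ be a simple $A$-module and let $N$ be the corresponding positive module. Choose a resolution $P_\bullet\to N$ as in \eqref{eq:res}. Since $N(1)$ is positive, there is a second finite resolution $Q_\bullet\to N$ with $T(-1)$ in place of $T$. By \eqref{eq:pos} the sequence \eqref{eq:res} stays exact under $\Hom_0(Q_a,-)$. Hence the identity of $N$ lifts to a map $Q_\bullet\to P_\bullet$. Its cone $E_\bullet$ is a bounded exact complex whose terms are sums of free modules and of summands of $T$ and $T(-1)$.

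Thus $\widehat E_\bullet$ is a bounded complex of projective $\Lambda$-modules. We claim that its homology is $S$. Since $E_\bullet$ is exact, we only need to compute the homology of $\Hom_0(T,E_\bullet(j))$ for $j\in\ZZ$.

If $j\ge1$ then $\Ext^i_R(T,E_a(j))_0=0$ for $i>0$ by \eqref{eq:pos}, and so $\Hom_0(T,E_\bullet(j))$ is exact.

Let $j\le0$. Then $\Sscr(T,E_a(j)[i])=0$ for $i<0$, by \eqref{eq:neg} and because $T$ is tilting. Let $0\to T\to F^0\to F^1\to\cdots$ be the right half of a complete free resolution. For any graded MCM module $E$ the complex
\[
\cdots\to\Hom_0(F^1,E)\to\Hom_0(F^0,E)\to\Hom_0(T,E)\to\Sscr(T,E)\to0
\]
has homology $\Sscr(T,E[-b-1])$ at the term $\Hom_0(F^b,E)$ and is exact elsewhere. It is therefore exact for $E=E_a(j)$. Each complex $\Hom_0(F^b,E_\bullet(j))$ is exact and $E_\bullet$ is bounded. We conclude that
\[
\Hom_0(T,E_\bullet(j))\to\Sscr(T,E_\bullet(j))
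\]
is a quasi-isomorphism. By \eqref{eq:neg} the target is zero for $j<0$, and for $j=0$ it is $\Sscr(T,P_\bullet)$. As $T$ is tilting, the homology of the latter in degree $a$ is $\Sscr(T,N[-a])$. This is $S$ for $a=0$ and zero otherwise, which proves the claim.

It follows that every finite dimensional graded $\underline\Lambda$-module has finite projective dimension over $\Lambda$.

\emph{Step 3: arbitrary modules.} Let $N$ be a graded MCM module. After a degree shift it is positive and has a resolution \eqref{eq:res}. The homology of the augmented complex $\widehat P_\bullet\to\widehat N$ is annihilated by $e$. By Step 2 it has finite projective dimension, and hence so has $\widehat N$.

Finally take a graded projective resolution of any graded $\Lambda$-module and let $\ell\ge\max(2,\dim R)$. The $\ell$-th syzygy is of the form $\widehat N$, where
\[
0\to N\to M_{\ell-1}\to\cdots\to M_0
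\]
is exact and the $M_a$ are MCM. By the depth lemma $N$ is MCM. So all graded $\Lambda$-modules have finite projective dimension. This applies in particular to the graded simple modules, of which there are finitely many up to shift. Hence the graded global dimension of $\Lambda$ is finite, and then the same holds for its global dimension.
\end{proof}

\subsection{Intersections of two quadrics}

\begin{proposition}\label{prop:two}
The homogeneous coordinate ring $R$ of a smooth intersection of two quadrics in $\PP^{N-1}$, with $N\ge5$ odd, has an NCR $\End_R(R\oplus T)$ with $T$ an MCM module.
\end{proposition}

\begin{proof}
The Koszul dual of $R$ is the graded Clifford algebra $C$ of the pencil of quadrics. Let $\Ascr=\qgr C$ be the category of graded $C$-modules modulo those of finite dimension. By Buchweitz's form of the BGG correspondence \cite[Appendix]{BEH} (see also \cite{Kapranov}) there is an equivalence $\Sscr\cong D^b(\Ascr)$. Under it the functor $\sigma=(1)[-1]$ corresponds to a degree shift of $C$-modules, so $\sigma$ restricts to an autoequivalence of $\Ascr$.

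The category $\Ascr$ is that of coherent modules over the sheaf of even Clifford algebras on the line parametrizing the pencil. The pencil has $N$ singular members, each of corank one. As $N$ is odd, $\Ascr$ is equivalent to the category of coherent sheaves on $\PP^1$ with $N$ orbifold points of order two \cite[\S3, \S5]{Kuz}. This is a weighted projective line. By \cite{GL} the category $\Ascr$ is hereditary and contains a tilting object $T$ whose endomorphism ring has finite global dimension. We have
\[
\Sscr(T,T(j)[i])=\Ext^{i+j}_\Ascr(T,\sigma^jT).
\]
If $i,j>0$ then $i+j\ge2$, and if $j<0$, $i\le0$ then $i+j<0$. In both cases the group vanishes. It also vanishes for $j=0$, $i>0$ since $T$ is tilting. So Proposition \ref{prop:criterion} applies.
\end{proof}

\subsection{Proof of Theorem \ref{th:cones}}
The implication (2)$\Rightarrow$(1) is clear.

Assume (3). The cone over a quadric has finitely many indecomposable graded MCM modules up to shift \cite{BEH,Knorrer}, and their direct sum gives an NCR as in the proof of Theorem \ref{th:main}. The cone over a cubic surface has a crepant NCR by \cite[Proposition 7.3, Remark 7.4]{VdB}. The remaining case is Proposition \ref{prop:two}. So (2) holds.

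Assume (1) and put $X=\Spec R$, $n=\dim X$. The Hodge module $K_X$ is supported at the vertex. Taking stalks in Proposition \ref{prop:known}\eqref{k1} identifies it with the local intersection cohomology in degree $n-1$. For a cone this is the primitive cohomology $H^{n-1}_{\mathrm{prim}}(V)$. Proposition \ref{prop:lci}\eqref{l2} with $k=\lfloor n/2\rfloor-1$ gives
\[
H^{p,n-1-p}_{\mathrm{prim}}(V)=0\qquad\text{for } 2p<n-1.
\]
By Hodge symmetry and the Lefschetz theorem $H^{p,q}(V)=0$ for all $p\ne q$. According to the classification of complete intersections of small Hodge level \cite{Rapoport}, the varieties with this property are those listed in (3).\qed

\section{The case of odd dimension}\label{sec:odd}

\subsection{Necessary conditions}
For odd $n$, Corollary \ref{cor:exponent} takes the following form.

\begin{corollary}\label{cor:odd}
Suppose that an isolated complete intersection singularity of odd dimension $n\ge3$ has a weak resolution. Then its embedding codimension is at most two. If it is a hypersurface then $\mex>(n-1)/2$.
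\end{corollary}

\subsection{Examples}
By Proposition \ref{prop:two} embedding codimension two occurs for every odd $n\ge3$. The bound on $\mex$ cannot be improved either. This follows from the next statement, which combines two known results.

\begin{proposition}\label{prop:curves}
Let $g\in(x,y)^2\subset\CC[[x,y]]$ be non-zero and reduced, and let $m\ge0$. Then
\[
R=\CC[[x,y,u_1,v_1,\dots,u_m,v_m]]/(g+u_1v_1+\cdots+u_mv_m)
\]
has an NCR $\End_R(R\oplus M)$ with $M$ an MCM module.
\end{proposition}

\begin{proof}
Let $M$ be an MCM module. As in Step 3 of the proof of Proposition \ref{prop:criterion}, the ring $\End_R(R\oplus M)$ has finite global dimension if and only if $\Hom_R(R\oplus M,N)$ has finite projective dimension for all MCM modules $N$. A surjection onto $N$ from a module in $\add(R\oplus M)$ is a right $\add(R\oplus M)$-approximation precisely when it is a right $\add M$-approximation in the stable category. So the condition says that every object of the stable category reaches $\add M$ after we replace it finitely many times by the cocone of such an approximation.

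Hence the existence of $M$ depends only on the stable category of MCM modules as a triangulated category. Kn\"orrer periodicity \cite{Knorrer} reduces us to $m=0$. For a reduced complete local ring of dimension one a suitable module is constructed in \cite{Leuschke}.
\end{proof}

For $g=x^a+y^a$ and $n=2m+1$ we obtain singularities with an NCR and $\mex=(n-1)/2+2/a$. They are not simple when $a\ge4$, so the parity hypothesis in Theorem \ref{th:main} is needed. We do not know whether $\mex>(n-1)/2$ is sufficient for an odd-dimensional isolated hypersurface singularity to have an NCR.

\end{document}
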